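\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsfonts,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[nottoc]{tocbibind}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\SO}{\text{SO}}
\newcommand{\eps}{\varepsilon}
\newcommand{\qi}{\mathbf{i}}
\newcommand{\qj}{\mathbf{j}}
\newcommand{\qk}{\mathbf{k}}
\newcommand{\hk}{\,\lrcorner\,}
\newcommand{\md}{\text{mod}}
\newcommand{\res}{\text{res}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\st}[1]{\medskip\noindent\textbf{#1:}}
\newcommand{\pf}{\medskip\noindent\textit{Proof:} }
\newcommand{\epf}{$\lozenge$\medskip}

\title{Infinitely Many Nearly-K\"{a}hler Structures on $\mathbb{CP}^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
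We prove that $\CP^3$ admits infinitely many pairwise non-isometric nearly-K\"{a}hler structures. Only the homogeneous one was known before. In particular, $\CP^3$ carries infinitely many Einstein metrics and is the link of infinitely many cones of holonomy $\text{G}_2$. \\
\indent The new structures collapse to a finite quotient of $\Sp^2 \times \Sp^3$, with Taub--NUT spaces forming along two spheres and Atiyah--Hitchin manifolds along two tori. The spheres must sit at a critical point of an interaction potential. We produce a non-degenerate critical point by determining the singularities of this potential and applying an equidistribution argument.
\end{abstract}

\tableofcontents

\section{Introduction}

\indent \indent A \textit{nearly-K\"{a}hler structure} on a $6$-manifold is an $\text{SU}(3)$-structure $(\Omega, \Upsilon)$ such that
\begin{align*}
d\Omega & = 3\,\text{Im}(\Upsilon) \\
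d\,\text{Re}(\Upsilon) & = 2\,\Omega \wedge \Omega.
\end{align*}
These equations say that the natural $\text{G}_2$-structure on the Riemannian cone is torsion-free \cite{Bar}. They imply that $\text{Ric} = 5g$.

The main difficulty in the subject has always been to find compact simply-connected examples. Each of $\Sp^6$, $\Sp^3 \times \Sp^3$, $\CP^3$ and $\text{SU}(3)/T^2$ carries a homogeneous one, and there are no further homogeneous examples \cite{But}. Foscolo and Haskins \cite{FH} found cohomogeneity-one structures on $\Sp^6$ and $\Sp^3 \times \Sp^3$, and conjectured that $\CP^3$ has no new structure of cohomogeneity one. Madnick \cite{Mad} developed the local theory in cohomogeneity two and asked for compact examples. Very recently, Zhou \cite{Zho} found infinitely many on $\Sp^2 \times \Sp^4$, by gluing Taub--NUT spaces into a collapsing circle bundle over $\Sp^2 \times \Sp^3$. He also outlines several further families, none of them on $\CP^3$.

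Thus, it has remained open whether $\CP^3$ carries a second nearly-K\"{a}hler structure. Even for Einstein metrics, the first inhomogeneous example on $\CP^3$ was obtained only this year, by Cao-Labora and Rodr\'{i}guez-V\'{a}zquez \cite{CR}.

\subsection{Methods and Main Results}

\indent \indent Our main result is the following.

\st{Theorem 1.1} There is a sequence of nearly-K\"{a}hler structures on the smooth manifold $\CP^3$ whose volumes tend to zero. In particular, $\CP^3$ admits infinitely many pairwise non-isometric inhomogeneous nearly-K\"{a}hler structures.

\medskip
With the Einstein constant fixed, volume is locally constant on the moduli space of Einstein metrics \cite[Ch.~12]{Bes}. Together with \cite{Bar}, this gives:

\st{Corollary 1.2} The moduli space of Einstein metrics on $\CP^3$ has infinitely many components. There are infinitely many non-isometric cone metrics of holonomy $\text{G}_2$ on $\R^+ \times \CP^3$.

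\medskip
Like Zhou, we begin with the quotient $B \cong \Sp^2 \times \Sp^3$ of the homogeneous $\Sp^3 \times \Sp^3$ by a circle. His surgery alone cannot yield $\CP^3$, because the generator of $H^2(B)$ survives as a class of square zero. We remove this class by dividing by a finite group $\Gamma$ of order $40n$, half of whose elements reverse the circle. The resulting singularities lie along two tori, and we fill them with Atiyah--Hitchin manifolds. We also insert Taub--NUT spaces along two spheres. This gives closed manifolds $M_k$, on which the circle has length $2\pi/3k$.

The spheres are free to move. Their positions $\tau \in \R^2$ must be critical for a potential $\cU(\tau)$, which is built from a Green's operator on $\Sp^3 \times \Sp^3$. Theorem 1.1 is the combination of three statements.

\st{Theorem 1.3} Let $n \equiv 1 \pmod{30}$ and $\tau^0 = (0, \pi/4)$. \\
\indent (a) For all $k$ in a suitable residue class modulo $4n$, the manifold $M_k$ is diffeomorphic to $\CP^3$. \\
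\indent (b) For infinitely many $n$, the point $\tau^0$ is a non-degenerate critical point of $\cU$. \\
\indent (c) For each such $n$ and all large $k$, the manifold $M_k$ admits a nearly-K\"{a}hler structure of volume $O(1/k)$.

\medskip
We have no formula for $\cU$. However, we can find its singularities exactly: they are cubic, and occur where the surfaces cross. For large $n$ they make the Hessian of $\cU$ oscillate in a way that prevents it from always being degenerate. The argument does not give an explicit $n$. Our method also leaves open the corresponding question for $\text{SU}(3)/T^2$.

Several ideas come from elsewhere. The use of Taub--NUT and Atiyah--Hitchin spaces to complete a collapsing circle bundle goes back to Sen \cite{Sen}, and was made rigorous in dimension four by Foscolo \cite{Fos} and Schroers--Singer \cite{SS}. Li \cite{Li} proposed fibering these spaces over submanifolds in $\text{G}_2$ geometry, following the circle collapse of Foscolo--Haskins--Nordstr\"{o}m \cite{FHN}. The spheres that we use appear in \cite{Zho}. So do the devices of adding auxiliary forms to the equations, and of moving the spheres to remove obstructions. Balancing conditions in gluing problems go back to Kapouleas \cite{Kap}. Our proofs do not use the results of \cite{Zho}, whose analysis assumes $\text{SU}(2) \times \text{U}(1)$ symmetry.

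\subsection{Organization}

\indent \indent In $\S$2, we set up the equations and the local models. In $\S$3, we construct $M_k$ and prove Theorem 1.3(a) (labeled Theorem 3.3). In $\S$4, we define $\cU$ and prove Theorem 1.3(b) (labeled Theorem 4.5). Approximate solutions are built in $\S$5, and the linearized problem is solved in $\S$6. In $\S$7, we prove Theorem 1.3(c) (labeled Theorem 7.2).

\st{Notation}
\begin{itemize}
\item We fix a cutoff function $\chi$ with $\chi(s) = 1$ for $s \leq 1$ and $\chi(s) = 0$ for $s \geq 2$.
\item The constant $\eta > 0$ is small, and is chosen last. It also serves as our H\"{o}lder exponent.
\item If $r$ is the distance to a submanifold, a bound $O(r^c)$ on a smooth tensor includes all of its derivatives. Tangential derivatives cost nothing, and each normal derivative costs $r^{-1}$.
\item The quaternion units are $\qi, \qj, \qk$, and $\mathbb{C} = \R + \R\qi$. The Laplacian $\Delta$ is non-negative.
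\end{itemize}

\section{The Equations and the Local Models}

\subsection{$\text{G}_2$-Cones}

\indent \indent Let $M$ be a closed $6$-manifold. All tensors on $\R \times M$ will be invariant under translation in the coordinate $t \in \R$. Put $d_c = d + c\,dt \wedge$, and let $d_c^*$ be its adjoint in $L^2(M)$. For a product metric, $d_cd_c^* + d_c^*d_c = \Delta + c^2$.

For a $\text{G}_2$-structure $\varphi$, write $\psi = \Theta(\varphi) = \ast\varphi$. A variation $a$ of $\varphi$ changes $\psi$ by $\Theta'a$ and the metric by $h(a)$. We use the type decompositions of \cite{Bry}. A nearly-K\"{a}hler structure gives a solution
$$\varphi = dt \wedge \Omega + \text{Im}(\Upsilon), \ \ \ \ \ \psi = \textstyle\frac{1}{2}\Omega^2 + dt \wedge \text{Re}(\Upsilon)$$
of the equations
\begin{equation*}
d_3\varphi = 0, \ \ \ \ \ d_4\Theta(\varphi) = 0, \tag{2.1}
\end{equation*}
which say that $e^{3t}\varphi$ is torsion-free. There is a converse.

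\st{Lemma 2.1} Let $\varphi$ be a $C^{1,\eta}$ solution of (2.1), with metric $g$, and suppose that $|\partial_t|, |dt| \leq 2$. Then $M$ admits a nearly-K\"{a}hler structure of volume at most $C\,\text{Vol}(M, g|_M)$, where $C$ is universal.

\pf The metric $\widehat{g} = e^{2t}g$ is Ricci-flat, and is smooth in harmonic coordinates \cite{DK}. Its completion adds one point at $t = -\infty$. The distance $f$ to that point is homogeneous of degree one, and $\frac{1}{2}e^t \leq f \leq 2e^t$.

By Laplacian comparison, $f^{-5}$ is subharmonic. By homogeneity, $\int f^{-5}\Delta(\chi(t+s))$ does not depend on $s$. Hence $f^{-5}$ is harmonic, so $f$ is smooth, and the equality case of the comparison gives $\text{Hess}(f^2) = 2\widehat{g}$. Thus, $\widehat{g}$ is a cone. Its link $\{f = 1\}$ is nearly-K\"{a}hler, and is a graph over $M$. The volume of the link is $7\,\text{Vol}\{f \leq 1\}$, which gives the bound. \epf

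To make (2.1) elliptic, we add auxiliary forms $b_5, b_6, b_7$ of the indicated degrees. Given a $\text{G}_2$-structure $\varphi$ and $A = (a, b_5, b_6, b_7)$, set
$$\mathcal{F}(A) = \left( d_3\widetilde{\varphi} + d_3^*b_5, \ \ \pi_{14}\widetilde{\pi}_{14}\big(d_4\Theta(\widetilde{\varphi}) + \widetilde{d}_4^{\,*}b_6\big) \right), \ \ \ \ \ \widetilde{\varphi} = \varphi + a.$$
Here a tilde means that the operator is formed using $\widetilde{\varphi}$.

\st{Lemma 2.2} If $A$ is $C^{1,\eta}$, the form $a$ is $C^0$-small, and $\mathcal{F}(A) = 0$, then $\widetilde{\varphi}$ solves (2.1).

\pf Pairing the first component with $d_3^*b_5$ gives $d_3\widetilde{\varphi} = 0$. Therefore, $d_4\Theta(\widetilde{\varphi})$ has type $14$ \cite{Bry}, and so equals $-\widetilde{\pi}_{14}\widetilde{d}_4^{\,*}b_6$. Pairing with $\widetilde{d}_4^{\,*}b_6$ shows that it vanishes. \epf

Let $D'$ be the linearization of $\mathcal{F}$ at $0$. For a vector field $Z$, let $\mathcal{L}Z = e^{-2t}\mathcal{L}_Z(e^{2t}g)$. We complete $D'$ to a square system:
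$$DA = \left(D'A, \ \ d_3b_5 + d_3^*b_7, \ \ d_4b_6, \ \ \mathcal{L}^*h(a)\right).$$

\subsection{The Homogeneous Space and Its Branes}

\indent \indent Let $X = \SO(4)$ be the space of oriented orthonormal frames $(p_0, p_1, p_2, p_3)$ of $\R^4$. Put $\beta_i = dp_0 \cdot p_i$, and $e_1 = dp_2 \cdot p_3$ and cyclically. Then $d\beta_1 = -\beta_2 \wedge e_3 - e_2 \wedge \beta_3$ and $de_1 = -e_2 \wedge e_3 - \beta_2 \wedge \beta_3$, and cyclically. It follows that
$$\Omega = \frac{1}{3\sqrt{3}}\sum_j e_j \wedge \beta_j, \ \ \ \ \ \Upsilon = \bigwedge_j \left(\frac{e_j}{3} + \frac{i\beta_j}{\sqrt{3}}\right)$$
is nearly-K\"{a}hler. The double cover of $X$ is the homogeneous $\Sp^3 \times \Sp^3$. From now on, $\varphi$ and $\psi$ denote the corresponding forms on $\R \times X$.

Rotation of $(p_2, p_3)$ is generated by a unit Killing field $K$, dual to $\theta_0 = \frac{1}{3}e_1$. The quotient is the space $B$ of orthonormal pairs $(p_0, p_1)$. The group $\SO(4)$ acts by automorphisms preserving $K$. The automorphism $w(p_0, p_1, p_2, p_3) = (p_0, -p_1, p_2, -p_3)$ commutes with $\SO(4)$, reverses $K$, and reverses the orientation of $B$. Write
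\begin{equation*}
K \hk \varphi = -dt \wedge \alpha + \varrho, \ \ \ \ \ K \hk \psi = -dt \wedge \nu + \varsigma. \tag{2.2}
\end{equation*}
Then $\alpha = \beta_1/\sqrt{3}$ and $\nu = \frac{1}{9}e_2 \wedge e_3 - \frac{1}{3}\beta_2 \wedge \beta_3$. Also, $d\alpha = -3\varrho$ and $d\nu = -4\varsigma$, where $\varsigma = \alpha \wedge \Omega$.

\st{Definition} A \textit{brane} is a closed surface $\Sigma \subset B$ on which $\alpha$ and $\nu$ vanish. Its tangent planes are complex lines in $\text{Ker}(\alpha)$. We orient $\Sigma$ by $\Omega$ and co-orient it by $\varsigma$.

\medskip
For a point $y \in \Sp^3$ and a great circle $C \subset \Sp^3$, set
$$S^\pm_y = \left\{\cos(\textstyle\frac{\pi}{6})\,p_0 \pm \sin(\frac{\pi}{6})\,p_1 = y\right\}, \ \ \ \ \ T_C = \{p_0 \in C, \ p_1 \perp C\}.$$
On the sphere $S^\pm_y$ we have $\beta_1 = 0$, $e_2 = \pm\sqrt{3}\beta_3$ and $e_3 = \mp\sqrt{3}\beta_2$. On the torus $T_C$, with $p_2$ tangent to $C$, we have $\beta_1 = \beta_3 = e_3 = 0$. So these surfaces are branes.

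The spheres of either sign fiber $B$ over $\Sp^3$, and $w(S^+_y) = S^-_y$. Up to an overall sign, the oriented spheres $S^+_y$ and $S^-_y$ are homologous to a fiber of $p_0$ and to its negative. Moreover,
\begin{equation*}
S^+_y \cap S^-_{y'} \neq \emptyset \iff \text{dist}(y,y') = \textstyle\frac{\pi}{3}, \ \ \ \ \ \ S^+_y \cap T_C \neq \emptyset \iff \text{dist}(y,C) = \frac{\pi}{6}. \tag{2.3}
\end{equation*}
In both cases there is one point of intersection, and the tangent planes there are complementary in $\text{Ker}(\alpha)$. If $Z \in \mathfrak{so}(4)$ moves $y$, then at that point
\begin{equation*}
\sqrt{3}\,\alpha(Z) = Zp_0 \cdot p_1 = \text{the rate of change of the distance in (2.3)}. \tag{2.4}
\end{equation*}

\subsection{The Taub--NUT and Atiyah--Hitchin Spaces}

\indent \indent Let $V = 1 + m\eps/2r$ on $\R^3 \setminus 0$, where $r = |x|$. Let $\theta$ be a connection form of period $2\pi\eps$ with $d\theta = -\ast dV$. The Gibbons--Hawking hyperk\"{a}hler forms are $\varpi_0 = \theta \wedge dx_0 + V dx_1 \wedge dx_2$, and cyclically.

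For $m = 1$, they extend to the Taub--NUT space $\text{TN} \cong \R^4$. For $m = -4$, they describe the double cover of the end of the Atiyah--Hitchin manifold $\text{AH}$, up to errors $O(e^{-cr/\eps})$ \cite{AH, SS}. The covering involution lifts $x \mapsto -x$ and reverses the circle. The manifold $\text{AH}$ retracts onto $\mathbb{RP}^2$, and the circle generates its fundamental group. Rotations of $\R^3$ lift to both spaces, projectively in the case of $\text{TN}$.

Let $N$ be either space. On $\R^3 \times N$, with $s_0 = t$, we have the torsion-free structure
\begin{equation*}
\varphi_{\md} = ds_{012} - \sum ds_i \wedge \varpi_i, \ \ \ \ \ \psi_{\md} = \text{vol}_N - \sum \ast_3 ds_i \wedge \varpi_i. \tag{2.5}
\end{equation*}
In the Gibbons--Hawking ansatz, $\text{vol}_N = V\theta \wedge dx_{012}$. So \textit{both forms are affine in $V$}.

At a point of a brane $\Sigma$, the form $\varphi$ is given by (2.5) with $V = 1$ and $\theta = \theta_0$. Here the $s_i$ are tangent to $\R \times \Sigma$, the $x_i$ are normal, and $\alpha = -dx_0$. Such frames form a $\text{U}(1)$-bundle over $\Sigma$. Hence there is an associated $N$-bundle $\mathbf{N} \to \Sigma$. When $N = \text{TN}$, we may twist it by any circle bundle on $\Sigma$. Given connections on these bundles, (2.5) defines a $\text{G}_2$-structure $\varphi_{\md}$ on $\R \times \mathbf{N}$.

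For the rest of this section, let $\eps = 1$. On $\text{TN}$, the form $\zeta = d(V^{-1}\theta)$ is anti-self-dual, is $O(r^{-2})$, and has $\int \zeta \wedge \zeta = -4\pi^2$. On $\text{AH}$, put $\zeta = 0$. We call a tensor on $\R^3 \times N$ \textit{decaying} if it is $t$-invariant and bounded by $C(1+r)^{-1/8}$.

\st{Lemma 2.3} A decaying form $f$ with $\Delta f = 0$ equals $\xi \wedge \zeta$ for a constant form $\xi$ on $\R^3$.

\pf A bounded harmonic form on this product is constant along $\R^3$ \cite[Lemma A.1]{Wlp}. So we may assume that $f$ is a form on $N$. On all forms except anti-self-dual $2$-forms we have $\Delta = \nabla^*\nabla$, and the maximum principle gives $f = 0$.

If $f$ is anti-self-dual, this applies to $df$, so $df = 0$. By the refined Kato inequality \cite{CGH}, $\Delta|f|^{1/2} \leq Cr^{-3}|f|^{1/2}$. Comparison with $r^{-9/10}$ shows that $f \in L^2$. The $L^2$ harmonic forms on $N$ are the multiples of $\zeta$ \cite{HHM}. \epf

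On $\R^3 \times N$, let $D$ and $D'$ denote the principal parts of our operators, so that $d_c$ becomes $d$ and $\mathcal{L}^*$ becomes a multiple of the divergence. For $(v,u) \in \Omega^1 \oplus \Omega^3$ and $\xi = (\xi_2, \xi_3) \in \Omega^2 \oplus \Omega^3$ on $\R^3$, put
$$\cE(v,u) = (v \wedge \zeta, u \wedge \zeta, 0, 0), \ \ \ \ \ \cE\xi = (\xi_2 \wedge \zeta, \xi_3 \wedge \zeta, 0, 0, 0).$$
The form $v \wedge \zeta$ has type $27$, and $\Theta'(v \wedge \zeta) = \ast v \wedge \zeta$. Therefore,
\begin{equation*}
D\cE = \cE D_S, \ \ \ \ \text{where} \ \ \ \ D_S(v,u) = (dv + d^*u, \, d\ast v). \tag{2.6}
\end{equation*}
Let $\Pi_Rf = -(4\pi^2)^{-1}\int_N \chi(r/R)\,f \wedge \zeta$. We apply $\Pi_R$ to the first two components of $A$, and to the first two components of $DA$. Since $\zeta$ is closed and has type $14$, integration by parts gives
\begin{equation*}
\Pi_RDA = D_S\Pi_RA + O(R^{-1/8}) \tag{2.7}
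\end{equation*}
for decaying $A$. The error comes only from $d\chi$.

\st{Lemma 2.4} \\
\indent (a) The operator $D$ is elliptic in all seven variables. \\
\indent (b) Suppose that $A$ is decaying and $DA = \cE\xi$, where $\xi$ and all of its derivatives are bounded. Then $A = \cE(v,u)$ for some bounded $(v,u)$.

\pf Suppose first that $DA = 0$. The equations $db_5 + d^*b_7 = 0$ and $da + d^*b_5 = 0$ give $\Delta b_7 = 0$ and $\Delta b_5 = 0$. By Lemma 2.3, $b_7 = 0$ and $d^*b_5 = 0$, so $da = 0$. Then $d\Theta'a$ has type $14$, whence $d\pi_{14}d^*b_6 = 0$. On $6$-forms, $d\pi_{14}d^* = \frac{2}{3}dd^*$. So $b_6$ is harmonic, and thus zero.

Now $a$ is an infinitesimal torsion-free deformation with $\text{div}\,h(a) = 0$. The linearized scalar curvature equation makes $\text{tr}\,h(a)$ harmonic, hence zero. So $a = \ast(\gamma \wedge \varphi_{\md}) + a_{27}$ for a $1$-form $\gamma$. By \cite[$\S$5.2]{Bry}, the components of $da = 0$ of types $1$ and $7$ say that $\gamma$ is divergence-free and curl-free. So $\gamma$ is harmonic, and thus zero. Therefore, $a$ is closed and coclosed, and $A = \cE(v,u)$ with $(v,u)$ constant. The same argument on plane waves in $\R^7$ proves (a).

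For (b), let $\Delta_S$ be the Laplacian of $\R^3$. By (2.6), $\Delta_SA - \cE D_S^*\xi$ is a decaying element of $\text{Ker}(D)$. So $\Delta_SA$ lies in the image of $\cE$. Subtract from $A$ an element of that image to arrange $\Pi_1A = 0$. Then $\Delta_SA = 0$, so $A$ is constant along $\R^3$. Letting $R \to \infty$ in (2.7) gives $DA = 0$, and hence $A = 0$. \epf

By (a), on a closed $6$-manifold the operator $e^{-i\lambda t}De^{i\lambda t}$ is invertible for large real $\lambda$. It differs from $D$ by a term of order zero. So $D$ \textit{has index zero}, and the same holds on the invariants of any finite symmetry group.

\section{The Manifolds $M_k$}

\subsection{The Configuration}

\indent \indent Fix $n \equiv 1 \pmod{30}$. A pair $(q,q')$ of unit quaternions acts on $\R^4$ by $y \mapsto qy\overline{q}'$. Let $\Lambda = \langle e^{\qj\pi/5}, \qi\rangle$, which has order $20$, and let $\Lambda' = \langle e^{\qi\pi/n}\rangle$. Define
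$$\Gamma_0 = (\Lambda \times \Lambda')/\pm 1, \ \ \ \ \sigma = (\qj, \qj), \ \ \ \ \Gamma = \Gamma_0 \cup \sigma\Gamma_0, \ \ \ \ \iota = (\qi, \qi), \ \ \ \ \widehat{\Gamma} = \Gamma \cup \iota\Gamma.$$
Elements of $\Gamma_0 \cup \iota\Gamma_0$ are called \textit{even}, and the others \textit{odd}. An even element $g$ acts on $X$ and $B$ by $g$, and an odd one acts by $wg$.

Since $n$ is prime to $10$, the group $\Gamma_0 \cong \Lambda \times \Z_n$ acts freely on $\Sp^3$. Put $Y = \Sp^3/\Gamma_0$. Then $H_1(Y) = \Z_{4n}$.

Modulo $\pm 1$, the odd elements of $\Gamma$ are the pairs $g = (q, e^{\qi s}\qj)$, where $s \in \frac{\pi}{n}\Z/2\pi\Z$ and $q$ is $\qj e^{\qj\pi l/5}$ or $\qk e^{\qj\pi l/5}$, with $|l| \leq 2$. Writing $\mu_l = \cos(\pi l/5)$, we compute
\begin{equation*}
e^{\qi\tau} \cdot ge^{\qi\tau'} = \begin{cases} \mu_l\cos(\tau + \tau' + s) & \text{if } q = \qj e^{\qj\pi l/5} \\ \mu_l\cos(\tau + \tau' + s - \frac{\pi}{2}) & \text{if } q = \qk e^{\qj\pi l/5}. \end{cases} \tag{3.1}
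\end{equation*}
Such an element is a half-turn about a great circle $C$ exactly when $q$ is imaginary. This happens for $l = 0$ in the first case, and always in the second.

The half-turns generate $\Gamma$. They form two conjugacy classes, represented by $(\qj, \qj)$ and $(\qk, \qj)$. Let $C_1 \ni 1$ and $C_2 \ni e^{\qi\pi/4}$ be the axes of these two. The fixed set in $B$ of a half-turn with axis $C$ is $T_C$, and no other non-trivial element of $\Gamma$ has a fixed point in $B$. In particular, these tori are disjoint.

For $\tau = (\tau_1, \tau_2)$ near $\tau^0 = (0, \frac{\pi}{4})$, put $y_i = e^{\qi\tau_i}$ and $S_i = S^+_{y_i}$.

\st{Definition} The \textit{configuration} consists of the $\Gamma$-orbits of $S_1$ and $S_2$, with mass $m_\Sigma = 1$, together with the tori $T_C$ fixed by the half-turns, with mass $m_\Sigma = -4$.

\medskip
The configuration is $\widehat{\Gamma}$-invariant, because $\iota$ fixes each $y_i$. Define $\tau_* \in (0, \frac{\pi}{2})$ by $\mu_1\cos\tau_* = \frac{1}{2}$. Then $2\cos\tau_* = \sqrt{5} - 1$, which has a Galois conjugate outside $[-2,2]$. So
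$$\tau_*/\pi \text{ is irrational.}$$

\st{Lemma 3.1} At $\tau = \tau^0$, the branes of the configuration are disjoint. Moreover, let $n_i$ be the number of odd $g \in \Gamma$, other than half-turns, with $y_i \cdot gy_i > \frac{1}{2}$. Then $n_1 - n_2 = \pm 2$.

\pf The points $y_1$ and $y_2$ lie in different $\Gamma_0$-orbits. For a half-turn, $y \cdot gy = \cos(2\,\text{dist}(y,C))$. So by (2.3), we need to check that $y_i \cdot gy_j \neq \frac{1}{2}$ for all odd $g$. The angles in (3.1) lie in $\frac{\pi}{4n}\Z$. The value $\frac{1}{2}$ is excluded for $l = 0$ since $3 \nmid n$, for $l = \pm 1$ by irrationality, and for $l = \pm 2$ since $\mu_2 < \frac{1}{2}$.

The elements counted by $n_i$ have $l = \pm 1$. So $\frac{1}{2}n_1$ counts the integers in $(-n\tau_*/\pi, n\tau_*/\pi)$. Since $n$ is odd, $\frac{1}{2}n_2$ counts the elements of $\Z + \frac{1}{2}$ in the same interval. These two numbers differ by one. \epf

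\subsection{The Circle Bundle}

\indent \indent We work at $\tau = \tau^0$; nearby values of $\tau$ are reached by an equivariant isotopy. We need four $\widehat{\Gamma}$-equivariant Hermitian line bundles on the complement of the branes. Odd elements act antilinearly on each of them. Recall that a co-oriented cycle of codimension two determines a line bundle, together with a section vanishing on the cycle.
\begin{itemize}
\item $L_0$ is the bundle $p_0^\perp \cap p_1^\perp$, whose unit circle bundle is $X$.
\item $L_1$ is determined by the sum, over $y \in \Gamma_0\{y_1, y_2\}$, of the chains
$$W_y = \{\cos(s)\,p_0 + \sin(s)\,p_1 = y \text{ for some } |s| \leq \textstyle\frac{\pi}{6}\},$$
oriented so that $\partial W_y = S^+_y + S^-_y$. It has degree $1$ around each sphere.
\item $L_2$ is determined by the sum, over all axes $C$, of the two solid tori into which $T_C$ divides $\{p_0 \in C\}$. Each is oriented to have boundary $T_C$. So $L_2$ has degree $2$ around each torus.
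\item $L_3$ is flat. It is given by the character $(q,q') \mapsto \kappa(q)(q')^n$ of the even subgroup, where $\kappa(\qi) = \qi$ and $\kappa(e^{\qj\pi/5}) = -1$. We let $\sigma$ act by complex conjugation.
\end{itemize}
Let $P$ be the unit circle bundle of $L_0^k \otimes L_1 \otimes L_2^{-2} \otimes L_3$. It has degree $m_\Sigma$ around each brane $\Sigma$. Near a sphere, $P$ is therefore the complement of the zero section in a twisted Taub--NUT bundle. Near a torus, more is required.

\st{Lemma 3.2} Multiply the action of $\iota$ on $P$ by $-1$ if necessary. Then near each $T_C$, the bundle $P$ is equivariantly isomorphic to the double cover of the end of the Atiyah--Hitchin bundle.

\pf Near $T_C$, we can write $P$ as the model bundle twisted by a line bundle $L'$ that extends over $T_C$. The half-turn fixes a real line bundle $L'_\R$ over $T_C$. We must find an orientation of $L'_\R$ that is invariant under the stabilizer of $T_C$.

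It suffices to treat $C = C_i$. The stabilizer is then generated by the half-turn, by $\iota$, and by a rotation $g_i$ along $C_i$. Here $g_1 = (e^{\qj\pi/5}, 1)$ and $g_2 = (-1,1)$. We find the contribution of each factor to $w_1(L'_\R)$ on the torus $T_C/\langle g_i\rangle$.

The bundle $L_0$ has a real section, namely the unit tangent of $C$. The factor of $L_2^{-2}$ belonging to $C$ is invariant under the $2$-torus that acts simply transitively on $T_C$. So it is pulled back from a bundle of degree $-4$ on $\R^3 \setminus 0$ with an antilinear lift of $x \mapsto -x$. Such bundles are classified by their degree, so this factor is the model bundle. The rest of $L_2^{-2}$ is a square, and contributes nothing.

In $L_1$, the chains $W_y$ with $y \notin C$ are exchanged in pairs by the half-turn, and contribute nothing. Those with $y \in C$ form one $\langle g_i\rangle$-orbit, and contribute the dual of the circle $\{p_0 = y_i\}$. The bundle $L_3$ contributes the same class, since the character takes the value $-1$ on $g_i$. Thus, $w_1(L'_\R) = 0$.

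It remains to show that $\iota$ acts on $L'$ by the same sign at its fixed points $(y_i, \qi y_i) \in T_{C_i}$, for $i = 1, 2$. This is clear for $L_3$ and for the square. It holds for $L_0$ and for the model factor, because left multiplication by $e^{\qi\pi/4}$ commutes with $\iota$ and carries the first point and axis to the second. For $L_1$, the sign is the parity of the number of chains $W_y$ through the point. The relevant $y$ are the points of $\exp(\frac{\qi\pi}{4n}\Z)$ within distance $\frac{\pi}{6}$ of $y_i$. Their number does not depend on $i$. \epf

\st{Definition} The closed $6$-manifold $M_k$ is obtained from $P/\Gamma$ by filling in Taub--NUT bundles along the two spheres and Atiyah--Hitchin bundles along the two tori. It carries the involution $\iota$.

\medskip
We choose the orientations in Lemma 3.2 for $k = 0$. For other $k$, we use those induced by the real section of $L_0$, for fixed orientations of $C_1$ and $C_2$.

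\subsection{The Diffeomorphism Type}

\st{Theorem 3.3} For all $k$ in some residue class modulo $4n$, the manifold $M_k$ is diffeomorphic to $\CP^3$.

\pf Put $B_0 = B/\Gamma_0$, the unit tangent bundle of $Y$, and put $\overline{B} = B_0/\sigma$. Let $\Sigma_0 \subset B_0$ be the union of the four spheres $S_i$ and $\sigma S_i$. Let $T \subset B_0$ be the union of the two tori.

There is a map $M_k \to \overline{B}$ whose fibers are points over the spheres, copies of $\mathbb{RP}^2$ over $T$, and circles elsewhere. The circle generates the fundamental group of every fiber, and it contracts at a sphere. Also, $\overline{B}$ and $Y/\sigma$ are simply-connected, because $\Gamma$ is generated by elements with fixed points \cite{Arm}. So $M_k$ is simply-connected. Its Euler characteristic is $4$. It is spin, because $\R \times M_k$ has a $\text{G}_2$-structure ($\S$5).

\medskip
\textit{Step 1: Homology.} The map $\overline{B} \to Y/\sigma$ has fibers $\Sp^2$, except over the branch link, where the fibers are discs. The base is a homology $3$-sphere. The Leray spectral sequence shows that $H_2(\overline{B}) = 0$, and that $H_3(\overline{B}) \to H_3(Y/\sigma) = \Z$ is onto.

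The first homology groups of the fibers of $M_k \to \overline{B}$ form a coefficient system whose chain complex is $\mathcal{C} = C_*(B_0, \Sigma_0)/(1+\sigma)$. The Leray spectral sequence of this map gives
$$H_2(M_k) = \text{Coker}\left(\partial_k \colon H_3(\overline{B}) \to H_1(\mathcal{C})\right).$$
Here $\partial_k$ sends a cycle to the zero locus of a generic section over it. There is also an exact sequence
$$H_1(B_0) = \Z_{4n} \to H_1(\mathcal{C}) \to \{(c_1, c_2) \in \Z^2 \colon c_1 + c_2 \text{ even}\} \to 0,$$
whose second map records endpoints on $S_1$ and $S_2$. To see exactness, suppose that $\partial c = (1+\sigma)c'$ for a $1$-chain $c$. Then $c'$ has augmentation zero, so $c' = \partial c''$, and $c - (1+\sigma)c''$ is a cycle.

The endpoints of $\partial_kz$ are the intersection numbers of $z$ with $S_1$ and $S_2$. Up to sign, both equal the degree of $z$ over $Y/\sigma$. So the image of $\partial_k$ in $\Z^2$ is $\Z(1,1)$.

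Since half-turns generate $\Gamma$, there is a sum $c$ of arcs in $Y$, with ends on the branch link, such that $c - \sigma c$ generates $H_1(Y)$. The fibers over $c$ form a $3$-cycle $z$ in $\overline{B}$ of degree zero. So $\partial_kz$ lies in the image of $\Z_{4n}$.

Choose a $\sigma$-invariant vector field $\mathsf{V}$ on $Y$ that is non-zero along $c$ and along the link, and that induces the chosen orientation of the link. Its projection to $p_1^\perp$ is an equivariant section of $L_0$ that does not vanish on $T$. On $z$, this section vanishes along the two lifts $p_1 = \pm\mathsf{V}/|\mathsf{V}|$ of $c$, each with multiplicity one. In $\mathcal{C}$, their sum is a lift of $c - \sigma c$. Therefore, $\partial_kz = \partial_0z \pm k\,(c - \sigma c)$.

For $k$ in a suitable class modulo $4n$, the element $\partial_kz$ thus generates the image of $\Z_{4n}$. Then $H_2(M_k) = \Z$, generated by $(c_1, c_2) = (2,0)$. The Euler characteristic and duality give $H_3(M_k) = 0$.

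\medskip
\textit{Step 2: The cup product.} Let $\vartheta$ be a $\sigma$-odd connection form of period $1$ on $P/\Gamma_0$, with curvature $F$. As currents, $dF = \delta_{\Sigma_0} - 4\delta_T$. Let $f$ be a $\sigma$-odd function on $B_0$ that equals $\frac{1}{2}$ near $S_1$, equals $-\frac{1}{2}$ near $S_2$, and vanishes near $T$.

Let $W$ be the $3$-chain swept out by $S^+_y$ as $y$ runs from $y_2$ to $y_1$. Let $G$ be a $\sigma$-even $2$-form on $B_0 \setminus \Sigma_0$ dual to $\frac{1}{2}(W - \sigma W)$, so that $dG = f\delta_{\Sigma_0}$. We may assume that $fF - G$ is smooth near $\Sigma_0$, and that $G$ is pulled back from $T$ near $T$. Then $x = d(f\vartheta) - G$ is a closed form on $M_k$. It takes the value $\pm 1$ on the generator of $H_2$, so it generates $H^2(M_k; \Z)$.

For each sphere $S \subset \Sigma_0$, let $F_S$ and $G_S$ be the integrals of $F$ and $G$ over a nearby sphere of the same family. Let $f_S = f|_S$ and $G_T = \int_TG$. On the boundary $\Sp^2 \times \Sp^2$ of a tubular neighborhood of $S$, we have
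$$\textstyle \int F^2 = 2F_S, \ \ \ \ \ \int F \wedge G = G_S + f_SF_S, \ \ \ \ \ \int G^2 = 2f_SG_S.$$
Stokes' theorem for $F \wedge G$ gives
\begin{equation*}
\textstyle\sum_S (f_SF_S + G_S) = 4G_T. \tag{3.2}
\end{equation*}
The fiber integral of $x^3$ is $\pm d(f^3F^2 - 3f^2F \wedge G + 3fG^2)$. Since $f_S^2 = \frac{1}{4}$, Stokes' theorem and (3.2) give
$$\int_{M_k}x^3 = \pm\frac{1}{8}\sum_S(f_SF_S - 3G_S) = \pm\frac{\delta}{2}, \ \ \ \ \text{where} \ \ \ \ \delta = G_T - \sum_SG_S.$$

We compute $\delta$ by counting crossings. Let $N_{ij} = N_{ji}$ be the number of odd $g \in \Gamma$ with $y_i \cdot gy_j > \frac{1}{2}$. Let $O_i$ be the number of half-turns with $y_i \cdot gy_i > \frac{1}{2}$. The chain $W$ meets another brane when $y$ crosses one of the walls (2.3). Complex lines in $\text{Ker}(\alpha)$ meet positively. So by (2.4), all outward crossings have the same sign, for spheres and tori alike. Up to that sign,
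$$W \cdot \sigma S_j = N_{1j} - N_{2j}, \ \ \ \ \ W \cdot T = O_1 - O_2,$$
and $W$ misses generic spheres of its own family. Hence $\sum G_S = N_{11} - N_{22}$ and $G_T = O_1 - O_2$. Since $N_{ii} - O_i = n_i$, Lemma 3.1 gives $|\delta| = 2$. So $\int x^3 = \pm 1$.

\medskip
\textit{Step 3: The Pontryagin class.} Away from the fillings, $TM_k$ is the sum of a flat line bundle and the pullback of $T\overline{B}$. Choose a $\sigma$-invariant connection on $TB_0$ that is pulled back from each brane near that brane. Since $H^4(B_0, \Sigma_0 \cup T; \R) = 0$, its Pontryagin form has an invariant primitive that vanishes near the branes.

So $p_1(M_k)$ is represented by a form supported in the fillings. Its integral over a fiber $N$ is the Pontryagin number of $N$ relative to the flat connection at infinity. For a hyperk\"{a}hler metric, the Pontryagin form is $-2$ times the Euler form, and the boundary terms vanish on an ALF end. Both $\text{TN}$ and $\text{AH}$ have Euler characteristic $1$. Using (3.2) again,
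$$\int_{M_k}p_1 \wedge x = \pm 2\left(\int_{S_1 + S_2}x + \int_Tx\right) = \pm\Big(\sum_S(f_SF_S - G_S) - 2G_T\Big) = \pm 2\delta = \pm 4.$$

By Wall's theorem \cite{Wal}, closed simply-connected spin $6$-manifolds with torsion-free homology are classified by $b_3$, the cup form, and $p_1$. These satisfy $p_1x \equiv 4x^3 \pmod{24}$. Choosing the sign of $x$ so that $x^3 = 1$, we get $p_1x = 4$. These are the invariants of $\CP^3$. \epf

\section{The Balancing Condition}

\subsection{The Linearized Operator on $X$}

\st{Lemma 4.1} The cokernel of $D$ on $X$ consists of the Killing fields of $X$, placed in the last component. The kernel is equivariantly isomorphic to the same space. In particular, no non-zero element of $\text{Ker}(D)$ is invariant under both $K$ and $\widehat{\Gamma}$.

\pf Let $DA = 0$. As in Lemma 2.4, $(\Delta + 9)b_7 = 0$ and $(\Delta + 9)b_5 = 0$, so both forms vanish. As in Lemma 2.2, $\pi_{14}d_4^*b_6 = 0$.

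Thus, on the cone, $d(e^{-4t}\ast b_6)$ has type $7$. So it equals $Z \hk e^{3t}\varphi$ for a vector field $Z$, and $Z$ is Killing because this form is closed. The length of $Z$ is homogeneous of degree $-6$. But along a ray of a cone, a Killing field is an affine function of the radius. So $Z = 0$. Then $d_4^*b_6 = d_4b_6 = 0$, whence $b_6 = 0$.

So $a$ solves the linearization of (2.1). After subtracting a Lie derivative along $f\partial_t$, we may assume that $h(a)(\partial_t, \partial_t) = 0$. Let $\gamma = h(a)(\partial_t, \cdot)$. On a Ricci-flat manifold, a homothetic vector field is dual to a $1$-form annihilated by $d^*d$. Linearizing this for $\partial_t$ gives $d^*d(e^{2t}\gamma) = 0$ on the cone. That is, $d^*\gamma = 0$ and $\Delta\gamma = 10\gamma$ on $X$. Since $\text{Ric} = 5g$, the form $\gamma$ is dual to a Killing field $Z$. Every Killing field of $X$ preserves $\varphi$.

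Subtracting the solution $dt \wedge (Z \hk \varphi)$ leaves an infinitesimal nearly-K\"{a}hler deformation. On $\Sp^3 \times \Sp^3$, every such deformation is a Lie derivative \cite{MNS, MS}. If $Z = 0$, then $a$ is a Lie derivative, and $\mathcal{L}^*h(a) = 0$ forces $a = 0$. So $A \mapsto Z$ is injective. The Killing fields lie in the cokernel and $D$ has index zero, which proves the first two claims.

The Killing fields commuting with $K$ form $\mathfrak{so}(4) \oplus \R K$. Those fixed by $\Gamma_0$ lie in the span of $K$ and right multiplication by $\qi$. Both of these are reversed by $\sigma$. \epf

\subsection{The Field of a Brane}

\indent \indent A \textit{field} is a pair $(F, a)$, consisting of a $2$-form $F$ on an open subset of $B$ and a $K$-invariant $3$-form $a$ over it, such that
\begin{equation*}
d_3a + F \wedge (K \hk \varphi) = 0, \ \ \ \ \ d_4\Theta'a + F \wedge (K \hk \psi) = 0. \tag{4.1}
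\end{equation*}
This is the linearization of (2.1) when the curvature $d\theta_0$ is also varied, by $F$. For example, $(d\theta_0, -\theta_0 \wedge (K \hk \varphi))$ is a field. The group $\SO(4) \times \langle w\rangle$ acts on fields, with $w$ acting on $F$ by $-w^*$.

Near a brane $\Sigma$, use normal coordinates. Let $F^0$ be the closed, radially invariant angular form of the normal connection, scaled to restrict to $-\ast d(1/2r)$ on each normal space. Let $a^0 = (2r)^{-1}\partial_V\varphi_{\md}$. Let $\overline{\delta}_\Sigma$ be the average of the current $\delta_\Sigma$ over $\SO(4)$ if $\Sigma$ is a sphere, and zero if $\Sigma$ is a torus. It is a smooth form cohomologous to $\delta_\Sigma$.

\st{Lemma 4.2} To each of the branes $\Sigma = S^\pm_y, T_C$ we can equivariantly assign a field $(F_\Sigma, a_\Sigma)$ on $B \setminus \Sigma$, with $dF_\Sigma = 2\pi(\delta_\Sigma - \overline{\delta}_\Sigma)$. Near $\Sigma$, the form $F_\Sigma - F^0$ is smooth, and $a_\Sigma = a^0 + O(r^{-\eta})$. There is also a smooth invariant field $(F_*, a_*)$ with $dF_* = 2\pi(\overline{\delta}_{S^+} + \overline{\delta}_{S^-})$.

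\pf Obtain $F = F_\Sigma$ by cutting off $F^0$ and adding a smooth form. With coefficients frozen at a point of $\Sigma$, the pair $(F^0, a^0)$ solves the leading part of (4.1), because (2.5) is torsion-free. So $F$ and a cutoff of $a^0$ solve (4.1) up to $O(r^{-1})$.

By Lemma 4.1, we can remove this error by a $K$-invariant correction $A$, at the cost of introducing the auxiliary forms. Here $A$ solves all the components of $D$ except possibly the last. The Green's operator is pseudodifferential of order $-1$, and the singular set has codimension three. So $A = O(r^{-\eta})$ \cite[$\S$18.2]{Hor}.

The equations now hold on $X$ as distributions. Both $K \hk \varphi$ and $K \hk \psi$ vanish on $\R \times \Sigma$ for every brane. Hence $dF \wedge (K \hk \varphi) = 0$ and $dF \wedge (K \hk \psi) = 0$. Applying $d_3$ to the first equation gives $b_5 = 0$.

The first equation in (4.1) implies that the left side of the second has type $14$. Indeed, this is the usual torsion identity: at any given point, $F$ agrees with the derivative of a local change of $\theta_0$. Applying $d_4$ now gives $d_4\pi_{14}d_4^*b_6 = 0$. So $b_6$ is smooth, and it vanishes as in Lemma 4.1.

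Finally, average over the stabilizer of $\Sigma$ and translate by the group. The same argument gives $(F_*, a_*)$. \epf

\subsection{Forces}

\indent \indent Let $S = S^+_y$. For a $K$-invariant $3$-form $a$ defined near $S$, put
$$\res(a) = (K \hk a, \ K \hk \Theta'a)|_{\R \times S}.$$
Call a pair $\xi = (\xi_2, \xi_3) \in \Omega^2 \oplus \Omega^3$ on $\R \times S$ \textit{closed} if $d_3\xi_2 = 0$. If $a$ belongs to a field, then $\res(a)$ is closed. A closed pair is determined by the forms $\alpha', \nu'$ on $S$ with $\partial_t \hk \xi = -(\alpha', \nu')$. For $Z \in \mathfrak{so}(4)$, define the \textit{force}
$$\Phi_Z(\xi) = \int_S \alpha(Z)\,\nu' - \alpha' \wedge (Z \hk \nu).$$
It vanishes when $Zy = 0$, so it defines a covector at $y$.

For a normal vector field $v$ along $S$, let $v^\flat = (v \hk K \hk \varphi)|_{\R \times S}$. By (2.5), $(v \hk K \hk \psi)|_{\R \times S} = \ast v^\flat$. So for any extension of $v$ to $B$, lifted horizontally to $X$,
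\begin{equation*}
\res(\mathcal{L}_v\varphi) = \cD v := (d_3v^\flat, \ d_4\ast v^\flat). \tag{4.2}
\end{equation*}

\st{Lemma 4.3} A closed pair $\xi \in C^\eta$ lies in the image of $\cD$ if and only if $\Phi_Z(\xi) = 0$ for all $Z$. In that case, there is a solution depending linearly on $\xi$, with $\Vert v\Vert_{C^{1,\eta}} \leq C\Vert\xi\Vert_{C^\eta}$.

\pf The symbol of $\cD$ is injective. This gives the estimate, and reduces us to smooth $\xi$. The equation reads $\mathcal{L}_v\alpha = \alpha'$ and $\mathcal{L}_v\nu = \nu'$ on $S$. The first condition determines $v$ from the function $\alpha(v)$. The second is then an $\SO(3)$-invariant elliptic equation of second order for $\alpha(v)$, so its operator is a non-zero multiple of $\Delta - \text{const}$.

Moving $y$ shows that the kernel contains the functions $\alpha(Z)$. These are the first spherical harmonics. Hence the cokernel has dimension three.

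The form $\alpha \wedge \nu$ is closed and $\SO(4)$-invariant, and its contraction with any vector vanishes on $S$. So $\Phi_Z(\cD v) = \int_SZ \hk \mathcal{L}_v(\alpha \wedge \nu) = 0$. Taking $\alpha' = 0$ shows that the $\Phi_Z$ span a space of dimension three. \epf

We now consider the force exerted on $S^+_y$ by the field of another brane. By equivariance, it is the differential in $y$ of a function:
\begin{align*}
& U_+(y \cdot y') \text{ for } S^+_{y'}, & & U_-(y \cdot y') \text{ for } S^-_{y'}, & & U_T(y \cdot g_Cy) \text{ for } T_C.
\end{align*}
Here $g_C$ is the half-turn about $C$. In the last case, we have used invariance under $\text{S}(\text{O}(2) \times \text{O}(2))$. The function $U_+$ is smooth on $[-1,1)$, while $U_-$ and $U_T$ are smooth on $[-1,1] \setminus \{\frac{1}{2}\}$. An $\SO(4)$-invariant field exerts no force.

Call a function \textit{tame} if its third derivative is absolutely continuous.

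\st{Lemma 4.4} \\
\indent (a) There is a constant $c \neq 0$ such that, with suitable constants of integration, the following functions are tame:
$$U_-(x) - c\,|x - \textstyle\frac{1}{2}|^3, \ \ \ \ \ \ U_T(x) - \frac{c}{8}\,|x - \frac{1}{2}|^3.$$
\indent (b) For $j \geq 1$, the $j$-th derivative of $U_+(\cos x)$ is $O(|x|^{-j})$ as $x \to 0$.

\pf For (b), the two spheres are everywhere at distance at least $c'|x|$ from each other, and the field is $O(r^{-1})$.

For (a), let $a$ be the field of the other brane $\Sigma$. Let $\alpha', \varrho', \nu', \varsigma'$ be the corresponding variations of the forms in (2.2). By (4.1), $d\alpha' = -3\varrho'$ and $d\nu' = -4\varsigma'$. Let $Z$ move $y$ at unit speed along a geodesic normal to the wall (2.3). Let $u$ be the signed distance to the wall, and let $S_u$ be the corresponding sphere. Differentiating the force by Cartan's formula gives
\begin{equation*}
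\frac{d\Phi_Z}{du} = \int_{S_u}Z \hk \big(3(Z \hk \varrho) \wedge \nu' - 4\alpha(Z)\,\varsigma' + 3\varrho' \wedge (Z \hk \nu) + 4\alpha' \wedge (Z \hk \varsigma)\big). \tag{4.3}
\end{equation*}
No derivatives of $a$ appear. By (2.5) and Lemma 4.2, the forms $\alpha', \varrho', \nu'$ are $O(r^{-\eta})$, while $\varsigma' = (2r)^{-1}dx_{012} + O(r^{-\eta})$. In particular, $\Phi_Z$ is continuous at $u = 0$.

Near the crossing, the normal coordinates $(x_0, x_1, x_2)$ of $\Sigma$ are coordinates on the $3$-manifold swept out by the $S_u$. At the crossing, $S_0$ is tangent to $\{x_0 = 0\}$, and $\alpha(Z) = 1/\sqrt{3}$ by (2.4). Also, $S_0$ projects to the $(x_1, x_2)$-plane with its complex orientation. Freezing coefficients, (4.3) is therefore
$$-\frac{2}{3}\int_{x_1^2 + x_2^2 \leq 1}\frac{dx_1\,dx_2}{\sqrt{x_1^2 + x_2^2 + u^2/3}} \ + \ \int_{S_u}O(r^{-\eta}) \ + \ \text{smooth}.$$
The first integral is a smooth function plus a non-zero multiple of $|u|$. This multiple is the same for spheres and for tori. The second integral is $C^1$, and its second derivative is $O(|u|^{-\eta})$, which is integrable.

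So in both cases, the potential is a tame function plus the same non-zero multiple of $|u|^3$. Finally, $x = \cos(\frac{\pi}{3} + u)$ for a sphere, while $x = \cos(\frac{\pi}{3} + 2u)$ for a torus. \epf

From now on, let $Z$ be left multiplication by $\qi$. The total force $\Phi_Z$ exerted on $S_i$ by the other branes of the configuration, weighted by their masses, is $\partial\cU/\partial\tau_i$. Here
\begin{equation*}
\cU(\tau) = \frac{1}{2}\sum_{i,j}\sum_{g \text{ odd}}U_-(y_i \cdot gy_j) \ - \ 4\sum_i\sum_{g \text{ half-turn}}U_T(y_i \cdot gy_i) \ + \sum_{g \text{ even}}U_+(y_1 \cdot gy_2), \tag{4.4}
\end{equation*}
with all sums over $g \in \Gamma$. We have omitted the terms $U_+(y_i \cdot gy_i)$ with $g$ even, since they do not depend on $\tau$.

\subsection{A Non-Degenerate Equilibrium}

\st{Theorem 4.5} The point $\tau^0$ is a critical point of $\cU$. It is non-degenerate for infinitely many $n \equiv 1 \pmod{30}$.

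\pf Put $\mathsf{P}_l(x) = \sum_sU_-(\mu_l\cos(x + s))$, summed over $s \in \frac{\pi}{n}\Z/2\pi\Z$. Define $\mathsf{T}_l$ in the same way from $U_T$. These functions are even and have period $\pi/n$. By (3.1),
\begin{align*}
\cU = \ & \frac{1}{2}\sum_{i,j,l}\left[\mathsf{P}_l(\tau_i + \tau_j) + \mathsf{P}_l(\tau_i + \tau_j - \textstyle\frac{\pi}{2})\right] \\
& - 4\sum_i\Big[\mathsf{T}_0(2\tau_i) + \sum_l\mathsf{T}_l(2\tau_i - \textstyle\frac{\pi}{2})\Big] + \mathsf{E}(\tau_1 - \tau_2).
\end{align*}
Here $\mathsf{E}(x) = \sum_{|l| \leq 2}\sum_sU_+(\mu_l\cos(x + s))$, where now $s \in \frac{\pi}{2n}\Z/2\pi\Z$. So $\cU$ is invariant under $\tau \mapsto 2\tau^0 - \tau$, and $\tau^0$ is critical.

Let $f$ be a continuous $2\pi$-periodic function of mean zero. Suppose that $f'$ is absolutely continuous, except for jumps $J_j$ at finitely many points $x_j$. Expanding $f$ in a Fourier series gives
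\begin{equation*}
\sum_{s \in \frac{\pi}{n}\Z/2\pi\Z}f(x + s) = -\frac{\pi}{2n}\sum_jJ_j\,\mathsf{B}\!\left(\frac{n(x_j - x)}{\pi}\right) + o(1/n), \tag{4.5}
\end{equation*}
where $\mathsf{B}$ is the $1$-periodic function equal to $x^2 - x + \frac{1}{6}$ on $[0,1]$.

We apply (4.5) to second derivatives. Tame terms then contribute $o(1/n)$ to the Hessian. By Lemma 4.4(a), the function $\frac{1}{2}U_- - 4U_T$ is tame. So the half-turn terms with $i = j$ are negligible. So are the terms $\mathsf{P}_{\pm 2}$, since $\mu_2 < \frac{1}{2}$. Up to $o(1/n)$, the Hessian of $\cU$ is therefore that of
$$\mathsf{P}_1(2\tau_1) + \mathsf{P}_1(2\tau_2) + (2\mathsf{P}_1 + \mathsf{P}_0)(\tau_1 + \tau_2) + (2\mathsf{P}_1 + \mathsf{P}_0)(\tau_1 + \tau_2 - \textstyle\frac{\pi}{2}) + \mathsf{E}(\tau_1 - \tau_2).$$

The third derivative of $U_-(\mu_1\cos x)$ has the same jump $J \neq 0$ at $x = \tau_*$ and at $x = -\tau_*$. Put $\vartheta_n = n\tau_*/\pi$ and $c_n = \mathsf{E}''(\frac{\pi}{4})$. By (4.5), the Hessian at $\tau^0$ is
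$$-\frac{\pi J}{2n}\left[\begin{pmatrix} w_1 + e & e \\ e & w_2 + e \end{pmatrix}\!(\vartheta_n) + o(1)\right] + c_n\begin{pmatrix} 1 & -1 \\ -1 & 1 \end{pmatrix}\!,$$
where
$$w_1(\vartheta) = 8\mathsf{B}(\vartheta), \ \ \ \ w_2(\vartheta) = 8\mathsf{B}(\vartheta + \textstyle\frac{1}{2}), \ \ \ \ e(\vartheta) = 4\mathsf{B}(\vartheta + \frac{1}{4}) + 4\mathsf{B}(\vartheta - \frac{1}{4}) + e_0.$$
The constant $e_0$ comes from $\mathsf{P}_0$. It does not depend on $n$, because $n \equiv 1 \pmod 6$.

We next show that $c_n$ does not oscillate. The terms of $\mathsf{E}$ with $l \neq 0$ are smooth, and contribute $O(n^{-j})$ for every $j$. The rest of $c_n$ is the sum of $(U_+ \circ \cos)''$ over the points of $\frac{\pi}{2n}(\Z + \frac{1}{2})$ modulo $2\pi$. Split this function into a smooth periodic part and a part supported in $|x| < 1$. The first part contributes a constant multiple of $n$, up to $O(n^{-j})$. The sum of the second part makes sense for all real $n$, and by Lemma 4.4(b) its fourth derivative in $n$ is $O(n^{-2})$. Hence
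\begin{equation*}
c_n - 4c_{n+30} + 6c_{n+60} - 4c_{n+90} + c_{n+120} = O(n^{-2}). \tag{4.6}
\end{equation*}

Suppose that the Hessian is degenerate for all large $n \equiv 1 \pmod{30}$. Its determinant is affine in $c_n$. Solving for $c_n$, we find that
$$\frac{2n}{\pi J}\,c_n = \Psi(\vartheta_n) + o(1), \ \ \ \ \ \Psi = \frac{w_1w_2 + e(w_1 + w_2)}{w_1 + w_2 + 4e},$$
as long as $\vartheta_n$ stays away from the finitely many zeros of the denominator. On each of finitely many intervals, the numerator of $\Psi$ is a quartic with leading coefficient $192$, and the denominator is a quadratic with leading coefficient $48$. So $\Psi$ is not constant on any interval.

The number $\omega = 30\tau_*/\pi$ is irrational, so the $\vartheta_n$ are dense modulo $1$. By (4.6), the fourth difference of $\Psi$ with step $\omega$ vanishes outside a finite subset of $\R/\Z$. For generic $\vartheta$, the sequence $j \mapsto \Psi(\vartheta + j\omega)$ is therefore a polynomial in $j$. It is bounded along an infinite subsequence, so it is constant. By density, $\Psi$ is constant. This is a contradiction. \epf

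\section{The Approximate Solutions}

\indent \indent Fix $n$, and let $\tau$ range over a small closed disc about $\tau^0$ on which the branes remain disjoint. All estimates will be uniform in $\tau$. Put
$$\eps = \frac{1}{3k}, \ \ \ \ \ r_1 = \eps^{1-\eta}, \ \ \ \ \ R = \eps^{7/8}, \ \ \ \ \ \ell = \eps^{3/4}.$$
We write $f \lesssim f'$ if $f \leq C\eps^{-C\eta}f'$, where the exponent $C$ does not depend on $\eta$. A quantity is \textit{small} if it is $\lesssim \eps^{1/64}$.

Let $r$ be the distance to the branes in $B$, extended over the fillings and made constant outside fixed tubular neighborhoods. Put $\rho = (r^2 + \eps^2)^{1/2}$. All objects on $M_k$ will be $\iota$-invariant. Away from the fillings, we view them as $\widehat{\Gamma}$-invariant objects on $P$.

Let $(F_1, a_1)$ be the sum of the fields $m_\Sigma(F_\Sigma, a_\Sigma)$ over the configuration, plus an invariant field. Using a multiple of $(F_*, a_*)$, we arrange that $dF_1 = 2\pi\sum m_\Sigma\delta_\Sigma$. Since $H^2(B; \R)$ is spanned by $d\theta_0$, we may also arrange that $F_1/2\pi$ represents $c_1(L_1 \otimes L_2^{-2})$. Then $P$ has an equivariant connection form $\theta$, of period $2\pi\eps$, with
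$$d\theta = d\theta_0 + \eps F_1.$$
We also write $K$ for the vertical field on $P$ with $\theta(K) = 1$. For a $K$-invariant form $f$ on $\R \times X$, let $f^\theta$ be the form on $\R \times P$ obtained by replacing $\theta_0$ with $\theta$. This commutes with pointwise algebra, and
\begin{equation*}
d_c(f^\theta) = (d_cf)^\theta + \eps F_1 \wedge (K \hk f). \tag{5.1}
\end{equation*}

Near a brane $\Sigma$, the bundle $P$ is the model bundle twisted by a line bundle $L'$. The connection $\theta$ induces a connection on $L'$ whose curvature, in our normalization, is smooth and uniformly bounded. Identify $L'$ with the pullback of $L'|_\Sigma$ by radial parallel transport.

For a sphere, we use $L'|_\Sigma$ and its connection to twist the Taub--NUT bundle. For a torus, Lemma 3.2 provides an invariant parallel real section of $L'|_\Sigma$, which trivializes it. In both cases, we obtain $\varphi_{\md}$ on the filling $\R \times \mathbf{N}$. Its Gibbons--Hawking connection form $\theta_{\md}$ satisfies $\theta - \theta_{\md} = O(r)$. Define
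$$\varphi_\eps = \chi(r/r_1)\,\varphi_{\md} + (1 - \chi(r/r_1))\,(\varphi + \eps a_1)^\theta.$$

\st{Lemma 5.1} For small $\eps$, the form $\varphi_\eps$ is a $\text{G}_2$-structure on $\R \times M_k$, and $M_k$ has volume $O(\eps)$. Near the spheres, $\varphi_\eps - \varphi_{\md} = O(\rho)$. The same holds near the tori. Moreover,
$$|d_3\varphi_\eps| + |d_4\Theta(\varphi_\eps)| \lesssim \eps^2/\rho^2,$$
and each derivative costs at most $\rho^{-1}$.

\pf The Gibbons--Hawking form is affine in $V$. So Lemma 4.2 gives $(\varphi + \eps a_1)^\theta - \varphi_{\md} = O(r + \eps r^{-\eta}) = O(r)$ for $r \geq r_1$. The exponentially small terms for $\text{AH}$ are negligible there.

The torsion of $\varphi_{\md}$ is bounded, because the fibers are hyperk\"{a}hler and the curvatures of the twisting connections are bounded. So the errors are $O(1) \lesssim \eps^2/\rho^2$ for $r \leq 2r_1$.

For $r \geq 2r_1$, the terms linear in $\eps$ cancel by (4.1) and (5.1). What remains consists of $\eps^2F_1 \wedge (K \hk a_1)$, $\eps^2F_1 \wedge (K \hk \Theta'a_1)$, and terms involving the quadratic remainder of $\Theta$. The leading parts of all of these vanish, because both forms in (2.5) are affine in $V$ and closed. Thus the remainder of $\Theta$ is $O(\eps^2r^{-1-\eta})$, and the errors are $O(\eps^2r^{-2-\eta})$. \epf

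\section{The Linear Theory}

\indent \indent We now form $\mathcal{F}$, $D$ and $D'$ using $\varphi_\eps$. At every point of $M_k$, a ball of radius comparable to $\rho$ has uniformly bounded geometry after rescaling, once we unwrap the circle. Taking H\"{o}lder seminorms on these balls, define
\begin{align*}
\Vert e\Vert_0 & = \sup\,(\rho/\eps)^{9/8}\left(|e| + \rho^\eta[e]_\eta\right) \\
\Vert A\Vert_1 & = \sup\,\eps^{-1}(\rho/\eps)^{1/8}\left(|A| + \rho|\nabla A| + \rho^{1+\eta}[\nabla A]_\eta\right).
\end{align*}
Let $\Vert A\Vert_*$ be the norm $\Vert \cdot \Vert_1$ of the components $a$ and $b_6$ alone. On $S = S_1 \sqcup S_2$ we use ordinary H\"{o}lder norms. H\"{o}lder seminorms at different scales in $[\eps, 1]$ differ by at most $\eps^{-\eta}$, which the symbol $\lesssim$ absorbs.

On the Taub--NUT fillings, let $\zeta = \eps\,d(V^{-1}\theta_{\md})$. This form is closed. It is the sum of a vertical part $\zeta_v = O(\eps^2/\rho^2)$ and a horizontal part of size $O(\eps)$. Define $\cE$ as in $\S$2.3, using $\zeta_v$ cut off at a fixed radius, and projecting the second component of $\cE\xi$ to type $14$. Define
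$$\Pi f = -\frac{1}{4\pi^2\eps^4}\int_N\chi(r/R)\,f \wedge \zeta,$$
and define $\Pi_\eps$ in the same way with $\eps$ in place of $R$. Then $\Vert\Pi e\Vert_{C^\eta} \lesssim \Vert e\Vert_0$ and $\Vert\cE\xi\Vert_0 \lesssim \Vert\xi\Vert_{C^\eta}$. The operator $\Pi\cE - 1$ is small.

By Lemma 5.1, in radial trivializations $D$ differs from the product operator by $O(\rho)\nabla + O(1)$. So (2.6) and (2.7) have the following consequences. First,
\begin{equation*}
\Vert D\cE(v,u) - \cE D_S(v,u)\Vert_0 \lesssim \Vert(v,u)\Vert_{C^\eta} + \eps^{7/8}\Vert(v,u)\Vert_{C^{1,\eta}}. \tag{6.1}
\end{equation*}
Second, if $\Vert A\Vert_1 \leq 1$, then
\begin{equation*}
\Vert\Pi A\Vert_{C^\eta} \lesssim R, \ \ \ \ \Vert\Pi A\Vert_{C^{1,\eta}} \lesssim 1, \ \ \ \ \Vert\Pi DA - D_S\Pi A\Vert_{C^\eta} \lesssim (\eps/R)^{1/8} = \eps^{1/64}. \tag{6.2}
\end{equation*}

\subsection{Solving Modulo the Zero Modes}

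\indent \indent We first make the zero modes massive. Put $\mathcal{J}(v,u) = (dt \wedge v + \partial_t \hk u, \ -dt \wedge \ast v)$ and $\mathcal{M} = \eps^{-1}\cE\mathcal{J}\Pi_\eps$.

\st{Lemma 6.1} For small $\eps$, the operator $D + \mathcal{M}$ is invertible, and $\Vert A\Vert_1 \leq C\Vert(D + \mathcal{M})A\Vert_0$.

\pf Since $\mathcal{M}$ is compact, the index is zero. So it suffices to prove the estimate. Suppose that it fails along a sequence $\eps \to 0$. By Schauder estimates and interpolation, there are sections $A$ with $\Vert A\Vert_1$ bounded and $\Vert(D + \mathcal{M})A\Vert_0 \to 0$, and points at which $\eps^{-1}(\rho/\eps)^{1/8}|A| = 1$.

Rescale by the value of $\rho$ at these points, normalize $A$, and pass to a limit. The limit is non-zero. If $\rho/\eps \to \infty$, then $\mathcal{M}$ disappears in the limit, because $\zeta_v$ decays like $\rho^{-2}$. In that case, the limit is also invariant along the unwrapped circle. There are three cases.

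\textit{Case 1: $\rho/\eps$ is bounded.} The limit is a decaying section on $\R^3 \times N$ with $DA = -\cE\mathcal{J}\Pi_1A$. By Lemma 2.4, $A = \cE(v,u)$ with $(v,u)$ bounded. For $\text{AH}$, this means $A = 0$. For $\text{TN}$, we get $(D_S + c\mathcal{J})(v,u) = 0$ for some $c > 0$. That is, $d_cv + d_c^*u = 0$ and $d_c^*v = 0$. So $\Delta + c^2$ annihilates $u$ and $v$, and both vanish.

\textit{Case 2: $\eps \ll \rho \ll 1$.} The limit solves a constant-coefficient elliptic system on $\R^2 \times (\R^3 \setminus 0)$, and is bounded by $Cr^{-1/8}$. The singularity is removable, since the system has order one and $\frac{1}{8} < 2$. A tempered solution is a polynomial. Since this one decays in $r$, it vanishes.

\textit{Case 3: $\rho$ is bounded below.} The limit is a solution of $DA = 0$ on the complement of the branes in $X$, invariant under $K$ and $\widehat{\Gamma}$. The singularities are again removable, so $A = 0$ by Lemma 4.1.

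Each case gives a contradiction. \epf

\st{Lemma 6.2} There is a linear operator $\mathcal{R}$ such that, whenever $\Vert e\Vert_0 \leq 1$, we have $\Vert\mathcal{R}e\Vert_1 \lesssim \eps^{-1/8}$ and $\Vert D'\mathcal{R}e - e + \cE\Pi e\Vert_0$ is small.

\pf Extend $e$ by zero in the last three components. Let $A = (D + \mathcal{M})^{-1}e$. Then $DA = e - \cE\xi$, where $\Vert\xi\Vert_{C^\eta} \lesssim 1$. Applying $\Pi$ and using (6.2), we see that $\xi + D_S\Pi A - \Pi e$ is small. Put $\mathcal{R}e = A - \cE\Pi A$. Both claims follow from (6.1) and (6.2), since $R/\eps = \eps^{-1/8}$. \epf

\subsection{Moving the Spheres}

\indent \indent It remains to solve for the zero modes. Since $\zeta$ is closed, we have an exact identity
\begin{equation*}
\Pi d_cf = d_c\Pi f + \partial f, \tag{6.3}
\end{equation*}
in which $\partial f$ is the term involving $d\chi(r/R)$. If $f$ is $K$-invariant on the shell $R \leq r \leq 2R$, we may integrate over the circle. This gives
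\begin{equation*}
\partial f = \pm\frac{1}{2\pi\eps^2}\int_{\R^3}V^{-1}\,d\chi(r/R) \wedge d\theta_{\md} \wedge (K \hk f). \tag{6.4}
\end{equation*}
Here $d\theta_{\md}$ is $\eps F^0$ plus a bounded form pulled back from $S$. Suppose that $K \hk f = \eps f_0$ on the shell, where $f_0$ is a form on $\{r \leq 2R\} \subset \R \times B$ with $|f_0| + \ell|\nabla f_0| \lesssim 1$. Then
\begin{equation*}
\partial f - f_0|_{\R \times S} \ \text{ is small}, \tag{6.5}
\end{equation*}
the errors being $\lesssim R/\ell + \eps/R + R^2/\eps$. To check the sign, take $f = \eps V^{-1}\theta_{\md} \wedge f_0$ with $f_0$ pulled back from $\R \times S$. Then $df$ has leading term $\zeta \wedge f_0$.

Given a pair $\xi$ on $\R \times S$, put
$$u = (\Delta + 9)^{-1}d_3\xi_2, \ \ \ \ \ \overline{\xi} = (\xi_2 - d_3^*u, \ \xi_3), \ \ \ \ \ \lambda_i(\xi) = \Phi_Z(\overline{\xi}|_{S_i}).$$
The pair $\overline{\xi}$ is closed. Each $\lambda_i$ is given by integration against a smooth section, and it annihilates $\SO(3)$-invariant pairs on $S_i$. Fix smooth, closed, $\iota$-invariant pairs $\xi^1, \xi^2$ with $\lambda_i(\xi^j) = \delta_{ij}$.

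\st{Lemma 6.3} There is a linear operator $\mathcal{A}$ such that, whenever $\Vert\xi\Vert_{C^\eta} \leq 1$,
$$\Vert\mathcal{A}\xi\Vert_* \lesssim \eps^{-1/4}, \ \ \ \ \ \Vert D'\mathcal{A}\xi\Vert_0 \lesssim 1, \ \ \ \ \ \Pi D'\mathcal{A}\xi - \xi + \textstyle\sum\lambda_i(\xi)\,\xi^i \ \text{ is small in } C^\eta.$$

\pf The $\iota$-invariant vectors at $y_i$ are the multiples of $Zy_i$. So Lemma 4.3 gives an $\iota$-invariant normal field $v$ with
$$\cD v = \overline{\xi} - \textstyle\sum\lambda_i(\xi)\,\xi^i, \ \ \ \ \ \Vert v\Vert_{C^{1,\eta}} + \Vert u\Vert_{C^{1,\eta}} \leq C.$$
Let $v_\ell = e^{-\ell^2\Delta}v$, where $\Delta$ is the connection Laplacian of the normal bundle. We take $\mathcal{A}\xi = A_1 + A_2 + A_3$, with the terms defined as follows.

\medskip
\textit{The non-closed part.} Let $A_1 = \cE(0,u)$, and let $b$ be its only non-zero component. Then $\Vert A_1\Vert_* = 0$, and $\Vert D'A_1\Vert_0 \lesssim 1$ by (6.1). We claim that $\Pi d_3^*b - d_3^*u$ is small.

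Write $d_3^* = \pm\ast d_{-3}\ast$. On sections with $\Vert e\Vert_0 \lesssim 1$, the operator $\Pi\ast + \ast\Pi$ is small. Also, $\ast b = -(\ast u)\,\zeta_v + O(\rho)\zeta_v\,u$, where the last term denotes a tensor of size $O(\rho|\zeta_v|)$ applied to $u$. So $\Pi\ast b + \ast u$ is small in $C^{1,\eta}$. In $\partial(\ast b)$, the leading term vanishes for reasons of degree, and the remainder is $\lesssim \eps/R + R$. The claim now follows from (6.3).

\medskip
\textit{High frequencies.} Let $A_2 = \cE((v - v_\ell)^\flat, 0)$. We have $\Vert v - v_\ell\Vert_{C^\eta} \lesssim \ell$, so $\Vert A_2\Vert_* \lesssim \ell/\eps = \eps^{-1/4}$. By (4.2), the operators $\cD$ and $D_S$ have the same symbol. So (6.1) shows that $D'A_2 - \cE\cD(v - v_\ell)$ is small.

\medskip
\textit{Low frequencies.} Extend $v_\ell$ to a neighborhood of the spheres by using $e^{-(\ell^2 + r^2)\Delta}v$ at distance $r$. Cut off at a fixed radius, and call the resulting vector field $\widetilde{v}$. Put $a = \eps\mathcal{L}_{\widetilde{v}}\varphi$. This form solves the linearization of (2.1) on $X$. It satisfies $\res(a) = \eps\cD v_\ell$ and $|\nabla^ja| \lesssim \eps(r + \ell)^{-j}$.

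Let $A_3$ have the single component $a^\sharp = (1 - \chi(r/r_1))\,a^\theta$. Then $\Vert A_3\Vert_* \lesssim \eps^{-1/8}$. Outside $r \leq r_1$, we have $\varphi_\eps - \varphi^\theta = O(\eps/r)$. Together with (5.1), this gives $|D'A_3| \lesssim \eps^2/\rho^2$.

The operator $\Pi$ annihilates forms of type $7$ up to a small error. So $\Pi D'A_3$ agrees with $(\Pi d_3a^\sharp, \Pi d_4\Theta'a^\sharp)$ up to a small error, where $\Theta'$ is taken at $\varphi_\eps$. Apply (6.3). Horizontal derivatives of $a^\sharp$ and $\Theta'a^\sharp$ are $\lesssim \eps/\ell$. So the terms $d_c\Pi f$ are $\lesssim R/\ell = \eps^{1/8}$. By (6.5), the terms $\partial f$ add up to $\cD v_\ell$ plus a small error.

\medskip
Altogether, $\Pi D'\mathcal{A}\xi$ differs from $(d_3^*u, 0) + \cD v$ by a small error, as required. \epf

\st{Proposition 6.4} For small $\eta$ and $\eps$, there are a linear operator $\mathcal{G}$ and linear functionals $\lambda_1', \lambda_2'$ such that
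$$D'\mathcal{G}e = e - \textstyle\sum\lambda_i'(e)\,\cE\xi^i.$$
If $\Vert e\Vert_0 \leq 1$, then $\Vert\mathcal{G}e\Vert_* \lesssim \eps^{-1/4}$ and $\lambda_i'(e) - \lambda_i(\Pi e)$ is small.

\pf Put $\mathcal{G}_0e = \mathcal{A}\Pi e + \mathcal{R}(e - D'\mathcal{A}\Pi e)$. By Lemmas 6.2 and 6.3,
$$D'\mathcal{G}_0e = (1 + \mathcal{N})e - \textstyle\sum\lambda_i(\Pi e)\,\cE\xi^i,$$
where $\mathcal{N}$ has small operator norm. Set $\mathcal{G} = \mathcal{G}_0(1 + \mathcal{N})^{-1}$ and $\lambda_i' = \lambda_i\Pi(1 + \mathcal{N})^{-1}$. \epf

\section{The Exact Solutions}

\indent \indent Let $e_\eps = \mathcal{F}(0)$. By Lemma 5.1, $\Vert e_\eps\Vert_0 \lesssim 1$. We first identify its obstruction.

\st{Lemma 7.1} The difference $\lambda_i(\Pi e_\eps) - \partial\cU/\partial\tau_i$ is small.

\pf Up to a small error, $\Pi e_\eps = (\Pi d_3\varphi_\eps, \Pi d_4\Theta(\varphi_\eps))$. Apply (6.3). We have $\zeta_v \wedge \varpi_j = 0$ and $\varphi_\eps - \varphi_{\md} = O(\rho)$. So $\Pi\varphi_\eps$ and $\Pi\Theta(\varphi_\eps)$ are bounded by $C(R^2/\eps + R^3/\eps^2)$, which is small. Since $\lambda_i$ is integration against a smooth section, the terms $d_c\Pi f$ make a small contribution.

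It remains to evaluate (6.4). Near $S_i$, write $a_1 = a_{\text{self}} + a_{\text{ext}}$, where $a_{\text{ext}} = \sum_{\Sigma \neq S_i}m_\Sigma a_\Sigma$. Then $a_{\text{ext}}$ is smooth near $S_i$, and $a_{\text{self}}$ is invariant under the stabilizer $\SO(3)$ of $S_i$. On the shell,
\begin{align*}
K \hk \varphi_\eps & = K \hk (\varphi + \eps a_{\text{self}}) + \eps\,K \hk a_{\text{ext}} \\
K \hk \Theta(\varphi_\eps) & = K \hk \Theta(\varphi + \eps a_{\text{self}}) + \eps\,K \hk \Theta'a_{\text{ext}} + O(\eps^2/R).
\end{align*}
Also, $d\theta_{\md}$ is $\SO(3)$-invariant up to a term of size $O(\eps)$, which changes (6.4) by $O(R^2/\eps)$.

By (6.5), the pair $(\partial\varphi_\eps, \partial\Theta(\varphi_\eps))$ is therefore the sum of an $\SO(3)$-invariant pair, the pair $\res(a_{\text{ext}})$, and a small error. The functional $\lambda_i$ annihilates the first of these. On the second it gives the total force on $S_i$, which is $\partial\cU/\partial\tau_i$. \epf

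\st{Theorem 7.2} Suppose that $\tau^0$ is a non-degenerate critical point of $\cU$. Then for all large $k$, the manifold $M_k$ admits a nearly-K\"{a}hler structure of volume $O(1/k)$.

\pf Write $\mathcal{F}(A) = e_\eps + D'A + Q(A)$. The remainder $Q$ involves only $a$ and $b_6$, and it is affine in their first derivatives. So as long as $\eps\Vert A\Vert_*$ and $\eps\Vert A'\Vert_*$ are less than a fixed small constant,
$$\Vert Q(A) - Q(A')\Vert_0 \leq C\eps\,(\Vert A\Vert_* + \Vert A'\Vert_*)\,\Vert A - A'\Vert_*.$$
Consider the map $e \mapsto -e_\eps - Q(\mathcal{G}e)$ on the ball $\Vert e + e_\eps\Vert_0 \leq 1$. By Proposition 6.4, both $\Vert Q(\mathcal{G}e)\Vert_0$ and the Lipschitz constant of this map are $\lesssim \eps^{1/2}$.

Now fix $\eta$ so that all small quantities tend to zero with $\eps$. The map is then a contraction for large $k$. Its fixed point $e = e(\tau)$ satisfies
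$$\mathcal{F}(\mathcal{G}e) = -\textstyle\sum\lambda_i'(e)\,\cE\xi^i.$$
By Proposition 6.4 and Lemma 7.1, $-\lambda'(e(\tau))$ converges to $\nabla\cU(\tau)$ as $k \to \infty$, uniformly in $\tau$.

For fixed $k$, identify the manifolds for different $\tau$ by an isotopy that respects the fillings. All of our operators then depend continuously on $\tau$, and so does $e(\tau)$. Since $\tau^0$ is non-degenerate, $\nabla\cU$ has degree $\pm 1$ on a small circle about $\tau^0$. So for large $k$, there is a point $\tau$ inside this circle with $\lambda'(e(\tau)) = 0$.

For this $\tau$, we have $\mathcal{F}(\mathcal{G}e) = 0$. The first component $a$ of $\mathcal{G}e$ satisfies $|a| \lesssim \eps^{3/4}$. By Lemma 2.2, the form $\varphi_\eps + a$ solves (2.1). Its metric is uniformly close to a product metric. Lemmas 2.1 and 5.1 now give the result. \epf

\noindent\textit{Proof of Theorem 1.1:} Choose $n$ as in Theorem 4.5, and let $k \to \infty$ in the residue class given by Theorem 3.3. By Theorem 7.2, we obtain nearly-K\"{a}hler structures on $\CP^3$ whose volumes tend to zero. Along a subsequence, the volumes are distinct and less than that of the homogeneous structure. These structures are pairwise non-isometric, and they are inhomogeneous by \cite{But}. $\lozenge$

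\end{document}
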